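\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bz}{\mathbb Z}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathsf E}
\newcommand{\bchi}{\boldsymbol\chi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Fourier frames for fractal measures with curved digit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite sets $B\subset\br^d$ for which every infinite convolution generated by $B$ and by sufficiently expanding matrices has a Fourier frame. The condition concerns only the curved part of the zero set of the mask of $B$. It holds for almost every set of at least five digits and for no set of at most four. For a non-collinear $B\subset\bz^2$ with irreducible digit polynomial and a large prime base, the self-similar measure has a Fourier frame if and only if $B$ is centrally symmetric. The digits of the Sierpi\'nski carpet give a non-spectral measure with a Fourier frame for every sufficiently expanding matrix. Strong expansion is needed: when the base is a Pisot unit, measures with integer digits have no Fourier frame above an explicit dimension.
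\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a Borel probability measure on $\br^d$ and write $e_\lambda(x)=e^{2\pi i\ip{\lambda}{x}}$. One calls $\mu$ \emph{spectral} if $L^2(\mu)$ has an orthonormal basis $E(\Lambda)=\{e_\lambda:\lambda\in\Lambda\}$, and \emph{frame-spectral} if it has a frame of this form, a \emph{Fourier frame}.

\medskip

The subject goes back to Fuglede \cite{Fug74}. Jorgensen and Pedersen \cite{JP98} found that the one-fourth Cantor measure is spectral and that the middle-third Cantor measure is not. Their construction rests on an arithmetic relation between the base and the digits, a Hadamard triple, and every such triple generates a spectral measure \cite{LaW02,DHL19}. Strichartz \cite{Str00} asked whether the middle-third Cantor measure is frame-spectral. Behind this question was the hope that frames would not need any arithmetic relation.

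\medskip

Lai and Wang \cite{LW17} constructed non-spectral fractal measures with Fourier frames. Dutkay, Emami and Lai \cite{DEL21} developed the method into a theory of frame towers on $\br^d$. The levels of a tower must become tight, and the examples of \cite{LW17} are not self-affine. More recent results have been negative. De Dios Pont, Liehr and Taylor \cite{DLT26} answered Strichartz's question by showing that no Cantor measure with odd base is frame-spectral. This was extended to roots of odd integers and to consecutive digits in \cite{FSW26,FW26}. Unequal weights and overlaps are further obstructions \cite{DL14,W26,WT26}.

\medskip

We show that the original hope is nevertheless justified for a large class of digit sets, and we identify the class. We consider the measures
\begin{equation}\label{mu}
\mu(\{R_j\},B)=\delta_{A_1B}*\delta_{A_2B}*\cdots,\qquad A_j=(R_j\cdots R_1)^{-1}.
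\end{equation}
Here $B\subset\br^d$ is finite, the $R_j$ are invertible real matrices with $\sup_j\|R_j^{-1}\|<1$, and $\delta_A$ is the uniform probability measure on $A$. If all $R_j$ equal $R$, we get the self-affine measure $\mu(R,B)$.

\medskip

\noindent{\bf Main result and organization of the paper.} The mask of $B$ is a function on the torus dual to the group generated by $B-B$. We call $B$ \emph{curved} if the zeros of the mask span the mean-zero functions on $B$, and still do so after finitely many cosets of proper subtori are discarded (Definition \ref{defcurved}). Our main result, Theorem \ref{main}, says that
\begin{quote}
\emph{$B$ is curved if and only if there is $\epsilon>0$ such that $\mu(\{R_j\},B)$ is frame-spectral whenever $\sup_j\|R_j^{-1}\|\le\epsilon$.}
\end{quote}
There is no exceptional set of matrices. In particular, all sufficiently expanding integer matrices are allowed.

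\smallskip

Section 2 studies curved sets. Almost every set of five or more points is curved, even on the line, and no smaller set is. Centrally symmetric, non-collinear subsets of $\bz^d$ with irreducible digit polynomial are also curved.

\smallskip

In Section 3 we construct the frames (Theorem \ref{exist}). To detect the $k$-th digit without detecting the constant function, a frequency must lie near a zero of the mask at level $k$. For an integer base, such a zero determines the frequency at all earlier levels, and this causes the failure for odd bases. We spread the frequencies along curved arcs of zeros. Fourier decay then makes the other levels almost independent of level $k$, and a Riesz product makes the sum over $k$ bounded. The weights are removed by the sampling theorem of Freeman and Speegle \cite{FS19}, a consequence of the solution of the Kadison--Singer problem \cite{MSS15}.

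\smallskip

Section 4 proves the converse. For $B\subset\bz^2$, and for sets of at most four digits, the failure already occurs for every large prime base (Theorem \ref{integer}). This classifies the frame-spectral measures $\mu(p,B)$ with $B\subset\bz^2$ and $p$ a large prime. We also obtain non-spectral self-affine measures, with integer matrix and integer digits, which have Fourier frames (Example \ref{carpet}).

\smallskip

In Section 5 we find an obstruction for Pisot units (Theorem \ref{pisot}). It shows that strong expansion cannot be replaced by separation in the main theorem. It also gives Bernoulli convolutions without Fourier frames whose base is not a root of an integer, for example the one with base $1+\sqrt2$.

\section{Curved digit sets}

A sequence $(f_k)$ in a Hilbert space is a \emph{frame} with bounds $0<C_1\le C_2$ if $C_1\|f\|^2\le\sum_k|\ip{f}{f_k}|^2\le C_2\|f\|^2$ for all $f$. The letter $C$ denotes constants which may change from line to line.

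Let $N=\#B\ge2$ and $\Delta=B-B$. Translating $B$ only translates the measure, so we assume that $0\in B$. The group $G$ generated by $B$ is free abelian of some rank $r$. We fix an isomorphism $G\cong\bz^r$ and write $\|g\|$ for the resulting maximum norm, keeping $|g|$ for the Euclidean norm in $\br^d$. The characters of $G$ form an $r$-dimensional torus $\widehat G$.

\subsection{The zero set of the mask}
We give $B$ the uniform probability measure. A character $\chi$ restricts to a unit vector $\be_\chi\in L^2(B)$. Let $P_\chi$ be the projection onto $\be_\chi$, and let $Q$ be the projection onto the space $\one^\perp$ of mean-zero functions. Put $V_\delta f(b)=f(b-\delta)$ if $b-\delta\in B$, and $V_\delta f(b)=0$ otherwise. Then
\begin{equation}\label{toep}
NP_\chi=\sum_{\delta\in\Delta}\chi(\delta)V_\delta .
\end{equation}
The \emph{mask} of $B$ and its zero set are
$$
m(\chi)=\frac1N\sum_{b\in B}\chi(b),\qquad Z=\{\chi\in\widehat G:m(\chi)=0\}.
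$$
For a measure $\sigma$ on $\widehat G$ we write $\widehat\sigma(g)=\int\chi(g)\,d\sigma(\chi)$, and similarly for a density with respect to Haar measure.

\begin{definition}\label{defcurved}
A \emph{flat} is a set $\{\chi:\chi(g)=\zeta\}$ with $g\in G\setminus\{0\}$ and $|\zeta|=1$. The set $B$, and any translate of it, is \emph{curved} if for every finite union $\mathcal F$ of flats the vectors $\be_\chi$, $\chi\in Z\setminus\mathcal F$, span $\one^\perp$.
\end{definition}

The set $Z$ is real algebraic. It is therefore a finite union of \emph{cells}, each Nash diffeomorphic to some $\br^n$ \cite[Proposition 2.9.10]{BCR98}. Thus each cell is parametrized as $(e^{2\pi i\phi_1(t)},\dots,e^{2\pi i\phi_r(t)})$, where $\phi:\br^n\to\br^r$ is a real analytic immersion and the $e^{2\pi i\phi_j}$ are algebraic functions of $t$. We call a cell \emph{curved} if it lies in no flat.

\begin{lemma}\label{cells}
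For a curved cell, $\phi(\br^n)$ lies in no affine hyperplane. The set $B$ is curved if and only if the vectors $\be_\chi$, with $\chi$ in a curved cell, span $\one^\perp$.
\end{lemma}

\begin{proof}
On a curved cell the $\phi_j$ are linearly independent over $\mathbb Q$ modulo constants. By Ax's theorem \cite[Theorem 3]{Ax71}, the field generated over $\bc$ by such functions $\phi_j$ and the $e^{2\pi i\phi_j}$ has transcendence degree at least $r+\operatorname{rank}(d\phi)=r+n$. The exponentials contribute at most $n$. Hence the $\phi_j$ are algebraically independent, and the first claim follows.

A flat meets a curved cell in a closed nowhere dense subset, and the remaining cells lie in finitely many flats. Since $\be_\chi$ is continuous in $\chi$, this gives the second claim.
\end{proof}

\begin{lemma}\label{sigma}
If $B$ is curved, there are a probability measure $\sigma$ on $Z$ and constants $a,\alpha>0$ such that
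$$
aQ\le N\int P_\chi\,d\sigma(\chi)\le NQ,\qquad |\widehat\sigma(g)|\le C(1+\|g\|)^{-\alpha}.
$$
\end{lemma}

\begin{proof}
Choose $N-1$ points in curved cells whose vectors span $\one^\perp$. Consider one of them, with parameter $t_0$. Take a polynomial curve in $\br^n$ through $t_0$ and through $r+1$ points with affinely independent images under $\phi$. Its image $\gamma$ under $\phi$ is an analytic curve lying in no affine hyperplane. So for each unit vector $v$, at each point some derivative of $\ip{v}{\gamma}$ is non-zero. By compactness and van der Corput's lemma (see \cite[Chapter VIII, \S3.2]{Ste93}),
$$
\Big|\int e^{2\pi i\ip{g}{\gamma(s)}}\psi(s)\,ds\Big|\le C(1+\|g\|)^{-\alpha}
$$
for some $\alpha>0$, where $\psi\ge0$ is a smooth bump which is positive at the chosen point.

Let $\sigma$ be the normalized sum of the $N-1$ resulting measures on $Z$. The operator $\int P_\chi\,d\sigma$ is a positive contraction which kills $\one$. A vector in its kernel is orthogonal to the chosen vectors, so it is constant.
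\end{proof}

\subsection{Examples}
For $B\subset\bz^d$, the \emph{digit polynomial} is the Laurent polynomial $p_B(z)=\sum_{b\in B}z^b$. Irreducibility is meant over $\bc$.

\begin{proposition}\label{examples}
\begin{enumerate}
\item If $N\le4$, then $Z$ is covered by the flats $\chi(\delta)=\zeta$ with $\delta\in\Delta\setminus\{0\}$ and $\zeta\in\{-1,e^{\pm2\pi i/3}\}$. In particular, $B$ is not curved.
\item If $N\ge5$ and $B\setminus\{0\}$ is linearly independent over $\mathbb Q$, then $B$ is curved.
\item Let $B\subset\bz^d$ be non-collinear, with $p_B$ irreducible. If $B$ is centrally symmetric, then it is curved. For $d=2$ the converse holds.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) At most four unit complex numbers with sum zero either contain an antipodal pair or form an equilateral triangle.

\smallskip

(2) Every unimodular vector $(z_b)_{b\in B}$ is a multiple of some $\be_\chi$. Those with sum zero whose entries are not all equal up to sign form a manifold $M$ of dimension $N-2$. A flat is given by an equation $\prod z_b^{n_b}=\zeta$ with $(n_b)\ne0$. Suppose that it contains an open subset of $M$. By Lagrange multipliers, at each point of this subset there is $w\in\bc\setminus\{0\}$ with $n_b=\operatorname{Re}(wz_b)$ for all $b$. Each $w$ allows only finitely many $(z_b)$, so $N-2\le2$, which is false.

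Hence finite unions of flats are nowhere dense in $M$. Finally, $M$ spans $\one^\perp$ because it contains all orderings of the $N$-th roots of unity.

\smallskip

(3) The polynomial $p_B$ is also irreducible in $\bc[G]$, and we work in $G\cong\bz^r$. Suppose that $B=c-B$. The function $\sum_be^{2\pi i\ip{b-c/2}{x}}$ on $\br^r$ is real and is positive at $0$. It also takes negative values. Otherwise the indicator of $B-c/2$ would be positive definite, and $B-c/2$ would be a group. So its zero set disconnects $\br^r$, and $Z$ has a cell of dimension $r-1$. The Laurent polynomials vanishing on this cell form a prime ideal containing $p_B$, whose quotient has transcendence degree $r-1$. This ideal is therefore $(p_B)$.

Let $f$ be orthogonal to $\be_\chi$ for all $\chi\in Z$ outside finitely many flats $\chi(g_i)=\zeta_i$. Put $F=\sum_b\overline{f(b)}z^b$. Then $p_B$ divides $F\prod_i(z^{g_i}-\zeta_i)$. It divides no binomial, because its Newton polytope is not a segment. So it divides $F$. Since $F$ is supported on $B$, comparing Newton polytopes shows that $F$ is a constant multiple of $p_B$. Thus $f$ is constant, and $B$ is curved.

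If $d=2$ and $B$ is not symmetric, then $p_B(z)$ and $p_B(z^{-1})$ are coprime. Both vanish on $Z$, so $Z$ is finite and $B$ is not curved.
\end{proof}

\section{Existence of Fourier frames}

Let $\mu=\mu(\{R_j\},B)$, with $\|R_j^{-1}\|\le\epsilon<1$ for all $j$. It is the image of the product measure on $B^{\mathbb N}$ under the map $\Theta(\omega)=\sum_jA_j\omega_j$. The \emph{no-overlap condition} will mean that $\Theta$ is injective on a set of full measure. In that case we identify $L^2(\mu)$ with $L^2(B^{\mathbb N})$, and
$$
e_\xi=\bigotimes_{j\ge1}\be_{\chi_j(\xi)},\qquad \chi_j(\xi)(g)=e^{2\pi i\ip{\xi}{A_jg}}.
$$
Let $\E_n$ be the projection onto the functions of the first $n$ digits. In this section, ``$\epsilon$ small'' never depends on the sequence $\{R_j\}$.

\begin{lemma}\label{unique}
Let $F\subset G$ be finite and let $\beta=\min\{|u|:u\in F\setminus\{0\}\}$. If $\epsilon$ is small in terms of $F$, then
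$$
\Big|A_M^{-1}\sum_{j\ge1}A_ju_j\Big|\ge\frac\beta2
$$
whenever all $u_j\in F$ and $u_1,\dots,u_M$ are not all zero.
\end{lemma}

\begin{proof}
Let $u_k$ be the first non-zero term. Then $A_k^{-1}\sum_jA_ju_j$ differs from $u_k$ by at most $\frac{\epsilon}{1-\epsilon}\max_F|u|$. The matrix $A_M^{-1}A_k=R_M\cdots R_{k+1}$ does not decrease lengths.
\end{proof}

We always take $\epsilon$ small enough for $F=\Delta+\Delta$. Then $\Theta$ is injective, and expansions $\sum A_j\delta_j$ with $\delta_j\in\Delta$ are unique.

\subsection{The cone of frame operators}
Let $S_\xi$ be the projection onto $e_\xi$. Let $\mathcal C$ be the set of finite sums $\sum c_iS_{\xi_i}$ with $c_i\ge0$, and let $\overline{\mathcal C}$ be its weak* closure in the bounded operators on $L^2(\mu)$.

\begin{proposition}\label{glue}
Suppose that there are $0<a\le b$ and operators $Y_n\in\overline{\mathcal C}$ such that $a(I-\E_n)\le Y_n\le b(I-\E_n)$ for all $n\ge0$. Then $\mu$ is frame-spectral.
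\end{proposition}

\begin{proof}
For any $n,n'$, the convex hull of $\{\E_lY_n\E_l:l\ge n'\}$ is at norm distance zero from $\mathcal C$. Otherwise a trace class operator would strictly separate these two convex sets of compact self-adjoint operators. This is impossible, since $Y_n$ is in the weak* closure of both.

Start with $n_0=0$ and $n_1=1$. Given $n_i<n_{i+1}$, choose $X_i\in\mathcal C$, an integer $n_{i+2}$, and a convex combination $X_i'$ of the operators $\E_lY_{n_i}\E_l$, $n_{i+1}\le l<n_{i+2}$, such that $\|X_i-X_i'\|\le2^{-i-2}a$. Then
$$
a(\E_{n_{i+1}}-\E_{n_i})\le X_i'\le b(\E_{n_{i+2}}-\E_{n_i}).
$$
Since $S_0=\E_0$, the operator $aS_0+\sum_iX_i$ lies between $\frac a2I$ and $(2b+a)I$. So there is an atomic measure $\Gamma$ on $\br^d$ with
$$
\frac a2\|f\|^2\le\int|\ip{f}{e_\xi}|^2\,d\Gamma(\xi)\le(2b+a)\|f\|^2,
$$
that is, a frame measure in the sense of \cite{DHW14}.

The theorem of Freeman and Speegle \cite{FS19} states that a bounded measurable family of vectors satisfying such inequalities for a $\sigma$-finite measure contains a sequence which is a frame. (Its relevance to frame measures is noted in \cite{W26}.) The sequence may have repetitions. Since the $e_\xi$ are unit vectors, each occurs at most $C_2$ times, where $C_2$ is the upper frame bound. Deleting the repetitions therefore leaves a frame.
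\end{proof}

The next lemma supplies elements of $\overline{\mathcal C}$. It is a weighted form of the fractal Plancherel formula of Strichartz \cite{Str90}. If $t\in\br^d$ has a finite expansion $t=\sum A_j\delta_j$ with $\delta_j\in\Delta$, put $U_t=\bigotimes_jV_{\delta_j}$. Otherwise put $U_t=0$.

\begin{lemma}\label{haar}
Let $\epsilon$ be small. If the finite sum $\Phi(\xi)=\sum_tc_te^{-2\pi i\ip{\xi}{t}}$ is non-negative on $\br^d$, then $\sum_tc_tU_t\in\overline{\mathcal C}$.
\end{lemma}

\begin{proof}
Let $\beta$ be as in Lemma \ref{unique} for $F=\Delta+\Delta$. Fix an even integrable $\psi\ge0$ whose Fourier transform $\kappa$ is supported in $\{|v|<\beta/4\}$ and satisfies $0\le\kappa\le\kappa(0)=1$. Take $\epsilon$ so small that $\kappa(v)\ge1/2$ for $|v|\le\frac{\epsilon}{1-\epsilon}\max_\Delta|\delta|$. We have
$$
N^M|\det A_M|\int\Phi(\xi)\psi(A_M^{\mathtt T}\xi)S_\xi\,d\xi=\sum_tc_tK_{M,t}\in\overline{\mathcal C},
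$$
where $K_{M,t}$ has the kernel $N^M\kappa\big(A_M^{-1}(\Theta(\omega)-\Theta(\omega')-t)\big)$.

Suppose that this kernel is not identically zero. By Lemma \ref{unique}, the word $(\omega_j-\omega_j')_{j\le M}$ takes a single value $\delta^M$ wherever the kernel is non-zero. Schur's test gives $\|K_{M,t}\|\le1$. A non-zero element of $\Delta$ has at most $N-1$ representations $b-b'$. So the integral of the kernel is at most $(1-1/N)^{s_M}$, where $s_M$ is the number of non-zero letters of $\delta^M$.

If $t=\sum A_j\delta_j$ is a finite expansion and $M$ is large, then $K_{M,t}=\bigotimes_{j\le M}V_{\delta_j}\otimes K_M$. Here $K_M$ acts on the digits after the $M$-th, does not depend on $t$, and satisfies $k_M:=\ip{K_M\one}{\one}\in[1/2,1]$. Testing on functions of finitely many digits shows that $k_M^{-1}K_{M,t}\to U_t$ weak*.

Suppose that $t$ has no finite expansion. Then $s_M\to\infty$ along those $M$ for which the kernel is non-zero. Indeed, $|t-\sum_{j\le M}A_j\delta_j^M|\le C\epsilon^M$, so a coordinatewise limit of words $\delta^M$ with $s_M$ bounded would be a finite expansion of $t$. Testing on bounded functions shows that $K_{M,t}\to0$ weak*. Hence $k_M^{-1}\sum c_tK_{M,t}\to\sum c_tU_t$.
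\end{proof}

\subsection{Construction of the frames}
All the arithmetic of the matrices is contained in the sets
$$
\mathcal R_k=\Big\{g\in G:\ A_kg=\sum_{j\ne k}A_ju_j\text{ for some }u_j\in\Delta+\Delta,\text{ almost all zero}\Big\}.
$$
For small $\epsilon$, the digits $u_j=u_j(g)$ are unique by Lemma \ref{unique}. These sets may be infinite, but they are always sparse.

\begin{lemma}\label{sparse}
Let $\alpha,\tau>0$. If $\epsilon$ is small in terms of $B,\alpha,\tau$, then $\sum_{g\in\mathcal R_k\setminus\{0\}}\|g\|^{-\alpha}\le\tau$ for all $k$.
\end{lemma}

\begin{proof}
Fix integers $h\ge2r/\alpha$ and $K>2\max_{\Delta+\Delta}\|u\|$. The map $(u^{(i)})_{0\le i<h}\mapsto\sum_iK^iu^{(i)}$ is injective on $(\Delta+\Delta)^h$, and its values have norm at most $K^h/2$. Let $T_0\ge K^h$, and take $\epsilon$ as in Lemma \ref{unique} for $F=\{g:\|g\|\le T_0\}$. That lemma shows that $\mathcal R_k\cap F=\{0\}$.

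For $g_0,\dots,g_{h-1}\in\mathcal R_k$ we have
$$
A_k\sum_iK^ig_i=\sum_{j\ne k}A_j\sum_iK^iu_j(g_i).
$$
By Lemma \ref{unique}, the element $\sum_iK^ig_i$ determines the inner sums on the right. It therefore determines all $u_j(g_i)$, and so all $g_i$. Consequently, for $T\ge1$,
$$
\#\{g\in\mathcal R_k:\|g\|\le T\}\le(3K^hT)^{r/h}\le K^r(3T)^{\alpha/2}.
$$
Summing over dyadic ranges bounds the series by $CT_0^{-\alpha/2}$, with $C$ independent of $T_0$. Take $T_0$ large.
\end{proof}

\begin{theorem}\label{exist}
Let $B\subset\br^d$ be curved. There is $\epsilon>0$ such that $\mu(\{R_j\},B)$ is frame-spectral for every sequence of invertible real matrices with $\sup_j\|R_j^{-1}\|\le\epsilon$.
\end{theorem}

\begin{proof}
Take $\sigma,a,\alpha$ from Lemma \ref{sigma}. Define
$$
\rho(\chi)=1-\frac1N+\frac1{N^2}\sum_{\delta\in\Delta}\chi(\delta).
$$
This function is positive because $\#\Delta\le N^2-N+1$. By \eqref{toep},
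$$
D:=N\int P_\chi\,\rho(\chi)\,d\chi=I-\frac1NQ.
$$
Fix $k>n\ge0$. Put $\rho_j=\rho$ and $D_j=D$ for $n<j<k$. Put $\rho_j=1$ and $D_j=I$ for all other $j\ne k$. Let $Q_{n,k}$ be the tensor product with $Q$ in position $k$ and $D_j$ in each position $j\ne k$. We will find $Y_{n,k}\in\overline{\mathcal C}$ with
\begin{equation}\label{level}
\frac a2\,Q_{n,k}\le Y_{n,k}\le2N\,Q_{n,k}.
\end{equation}

Let $\sigma_J$ be the Fej\'er means of $\sigma$. They are non-negative trigonometric polynomials with $|\widehat{\sigma_J}|\le|\widehat\sigma|$ and $\widehat{\sigma_J}\to\widehat\sigma$ pointwise. Apply Lemma \ref{haar} to
$$
\Phi(\xi)=\sigma_J(\chi_k(\xi))\prod_{j\ne k}\rho_j(\chi_j(\xi)).
$$
A term in the expansion of $\Phi$ has frequency $t=A_kg'+\sum_{j\ne k}A_jh_j$ and coefficient $\widehat{\sigma_J}(g')\prod_{j\ne k}\widehat{\rho_j}(h_j)$, where $g'\in G$ and $h_j\in\Delta$. We have a finite expansion $t=\sum A_j\delta_j$ exactly when $g=g'-\delta_k$ belongs to $\mathcal R_k$ and $u_j(g)=\delta_j-h_j$ for $j\ne k$. We group the terms according to $g$ and let $J\to\infty$. By Lemmas \ref{sigma} and \ref{sparse}, the convergence is dominated and holds in norm. We obtain
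\begin{equation}\label{expand}
Y_{n,k}:=\sum_{g\in\mathcal R_k}M_g\otimes\bigotimes_{j\ne k}W_j(u_j(g))\in\overline{\mathcal C},
\end{equation}
where $M_g$ acts in position $k$ and, by \eqref{toep},
\begin{align*}
M_g&=\sum_{\delta\in\Delta}\widehat\sigma(g+\delta)V_\delta=N\int\chi(g)P_\chi\,d\sigma(\chi),\\
W_j(u)&=\sum_{\delta\in\Delta}\widehat{\rho_j}(\delta-u)V_\delta=N\int\overline{\chi(u)}P_\chi\,\rho_j(\chi)\,d\chi.
\end{align*}

Since $W_j(0)=D_j$, the term $g=0$ in \eqref{expand} lies between $aQ_{n,k}$ and $NQ_{n,k}$. Let $g\ne0$. The first formula for $M_g$ gives $\|M_g\|\le C\|g\|^{-\alpha}$. The second gives $M_g=QM_gQ$, because $\sigma$ is carried by $Z$. By the Cauchy--Schwarz inequality,
$$
|\ip{W_j(u)f}{f'}|\le\|D_j^{1/2}f\|\,\|D_j^{1/2}f'\|,
$$
so $D_j^{-1/2}W_j(u)D_j^{-1/2}$ is a contraction. The term with index $g$ therefore equals $Q_{n,k}^{1/2}X_gQ_{n,k}^{1/2}$, where $\|X_g\|\le C\|g\|^{-\alpha}$ and $C$ depends only on $B$ and $\sigma$. By Lemma \ref{sparse}, $\sum_{g\ne0}\|X_g\|\le a/2$ when $\epsilon$ is small, uniformly in $n$ and $k$. This proves \eqref{level}.

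Since $Q=N(I-D)$, the sum over $k$ telescopes:
$$
\sum_{k=n+1}^lQ_{n,k}=N\Big(I-\bigotimes_{n<j\le l}D\Big).
$$
Decompose $L^2(B^{\mathbb N})$ orthogonally according to the finite set of positions in which a tensor has its factor in $\one^\perp$, the other factors being constant. If $s$ of these positions exceed $n$, then $\sum_{k>n}Q_{n,k}$ acts as the scalar $N(1-(1-1/N)^s)$. This is $0$ for $s=0$ and lies in $[1,N]$ otherwise. Hence $Y_n=\sum_{k>n}Y_{n,k}$ converges strongly, belongs to $\overline{\mathcal C}$, and satisfies
$$
\frac a2(I-\E_n)\le Y_n\le2N^2(I-\E_n).
$$
Proposition \ref{glue} completes the proof.
\end{proof}

\section{Necessity of curvature}

We first pass from a frame to a measure on the zero set. The use of dominated convergence with the summable weights $|\widehat\mu(\lambda)|^2$ comes from \cite{DLT26}; see also \cite{FSW26,FW26}. For $\bchi=(\chi_1,\dots,\chi_l)\in\widehat G^l$, write $\be_{\bchi}=\be_{\chi_1}\otimes\dots\otimes\be_{\chi_l}$.

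\begin{lemma}\label{limit}
Suppose that $\mu$ has no overlap and has a Fourier frame with bounds $C_1,C_2$. Let $H\subset\widehat G^l$ be a closed subgroup such that, for infinitely many $n$, we have $(\chi_{n+1}(\xi),\dots,\chi_{n+l}(\xi))\in H$ for all $\xi$. Then there is a measure $\nu$ on $H$ with
\begin{equation}\label{bessel}
\int|\ip{F}{\be_{\bchi}}|^2\,d\nu\le C_2\|F\|^2,\qquad F\in L^2(B^l).
\end{equation}
Moreover, if $F$ depends only on the positions in a set $W$, then
\begin{equation}\label{lower}
C_1\|F\|^2\le C_2|\ip{F}{\one}|^2+\sum_{k\in W}\int_{\chi_k\in Z}|\ip{F}{\be_{\bchi}}|^2\,d\nu.
\end{equation}
The same holds if $G$ is replaced by any finitely generated subgroup of $\br^d$ containing $B$.
\end{lemma}

\begin{proof}
Let $E(\Lambda)$ be the frame, and put
$$
\nu_n=\sum_{\lambda\in\Lambda}\ \prod_{j\notin(n,n+l]}|m(\chi_j(\lambda))|^2\ \delta_{(\chi_{n+1}(\lambda),\dots,\chi_{n+l}(\lambda))}.
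$$
The frame inequality for $F(\omega_{n+1},\dots,\omega_{n+l})$ says that $\int|\ip{F}{\be_{\bchi}}|^2d\nu_n$ lies between $C_1\|F\|^2$ and $C_2\|F\|^2$. Summing over an orthonormal basis shows that $\nu_n$ has mass at most $C_2N^l$. Let $\nu$ be a weak limit point along the given values of $n$. It is carried by $H$ and satisfies the same two inequalities. In particular, its mass at the identity is at most $C_2$.

Let $\varphi$ be continuous and vanish at the identity. Since $\sum_\lambda|\widehat\mu(\lambda)|^2\le C_2$ and $\chi_j(\lambda)\to1$ for each $\lambda$,
$$
\int\varphi\prod_{j=1}^l|m(\chi_j)|^2\,d\nu_n=\sum_\lambda\varphi(\chi_{n+1}(\lambda),\dots,\chi_{n+l}(\lambda))\,|\widehat\mu(\lambda)|^2\longrightarrow0.
$$
So $\nu$-almost every $\bchi$ other than the identity has some $\chi_k\in Z$. If this happens for some $k\notin W$, then $\ip{F}{\be_{\bchi}}=0$. This gives \eqref{lower}.
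\end{proof}

We will use \eqref{bessel} as follows. If $\Pi$ is an orthogonal projection whose range contains $\be_{\bchi}$ for all $\bchi$ in a Borel set $S$, then
\begin{equation}\label{proj}
\int_S|\ip{F}{\be_{\bchi}}|^2\,d\nu\le C_2\|\Pi F\|^2.
\end{equation}

\subsection{The characterization}

\begin{theorem}\label{main}
For a finite set $B\subset\br^d$ with at least two elements, the following are equivalent.
\begin{enumerate}
\item $B$ is curved.
\item There is $\epsilon>0$ such that $\mu(\{R_j\},B)$ is frame-spectral for every sequence of invertible real matrices with $\sup_j\|R_j^{-1}\|\le\epsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{exist} shows that (1) implies (2). Suppose that $B$ is not curved. There are flats $\chi(g_i)=\zeta_i$, $1\le i\le s$, and a unit vector $f\in\one^\perp$ which is orthogonal to $\be_\chi$ for every $\chi\in Z$ outside these flats. Choose digits $b,b'$ with $c=\frac12|f(b)-f(b')|>0$, and let $\delta=b-b'$. Fix any $\epsilon$ small enough to guarantee no overlap. We construct a sequence with $\|R_j^{-1}\|\le\epsilon$ for which there is no Fourier frame.

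For each $L\ge2$ we define a finite block of similarity matrices. It ends with $\epsilon I,\epsilon^2I,\dots,\epsilon^LI$, and we label these positions $1,\dots,L$. It has one more position for each triple $o=(i,k,j)$ with $1\le i\le s$, $1\le k,j\le L$ and $j\ne k$. There we put a similarity $A_o$ with
$$
A_o\delta=\epsilon^j\delta+n_o\epsilon^kg_i,
$$
where $n_o$ is an integer such that $|f(b')-\zeta_i^{n_o}f(b)|\ge c$. There are arbitrarily large such integers, since the powers of $\zeta_i$ return arbitrarily close to $1$. So we can arrange that the similarity ratios decrease by a factor of at least $1/\epsilon$ at each step of the block.

Concatenate these blocks, using each $L$ infinitely often. Multiply each block by a small scalar, so that the ratios decrease in the same way along the whole sequence $A_0=I,A_1,A_2,\dots$. Then $R_j=A_j^{-1}A_{j-1}$ satisfies $\|R_j^{-1}\|\le\epsilon$.

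Assume that the resulting measure has a Fourier frame, and fix $L$. Lemma \ref{limit} applies to the positions of the $L$-th block, with $H$ defined by the relations
$$
\chi_o(\delta)=\chi_j(\delta)\,\chi_k(g_i)^{n_o},\qquad o=(i,k,j).
$$
Let $F$ be the tensor product with $f$ in the positions $1,\dots,L$ and $\one$ elsewhere. On the set $\chi_k\in Z$, the product $\ip{F}{\be_{\bchi}}$ vanishes unless $\chi_k(g_i)=\zeta_i$ for some $i$.

Fix $i$ and $k$, and suppose that $\bchi\in H$ and $\chi_k(g_i)=\zeta_i$. For each $j\ne k$ and $o=(i,k,j)$, the vector $\be_{\chi_j}\otimes\be_{\chi_o}$ lies in the hyperplane
$$
\{v\in L^2(B^2):v(b',b)=\zeta_i^{n_o}v(b,b')\}.
$$
The squared distance from $f\otimes\one$ to this hyperplane is at least $c^2/(2N^2)$. The $L-1$ pairs of positions $(j,o)$ are disjoint. So we may apply \eqref{proj} to the tensor product of the projections onto these hyperplanes. With \eqref{lower}, this gives
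$$
C_1\le C_2\,sL\Big(1-\frac{c^2}{2N^2}\Big)^{L-1},
$$
which is false for large $L$.
\end{proof}

\subsection{Integer bases}
In low rank, the failure can be seen on self-similar measures. We write $\mu(R,B)$ for $\mu(RI,B)$ when $R$ is a number.

\begin{theorem}\label{integer}
Suppose that $B$ is not curved, and that $r\le2$ or $N\le4$. There is a positive integer $q$ such that $\mu(R,B)$ is not frame-spectral for any integer $R\ge2$ which is prime to $q$ and gives no overlap. For $N\le4$ one can take $q=6$.

In particular, if $B\subset\bz^2$ and $p$ is a sufficiently large prime, then $\mu(p,B)$ is frame-spectral if and only if $B$ is curved.
\end{theorem}

\begin{proof}
We claim that the cells which are not curved are covered by finitely many flats
$$
\chi(b_i-b_i')=\zeta_i,\qquad b_i,b_i'\in B,\quad\zeta_i\ne1.
$$
For $N\le4$ this is Proposition \ref{examples}(1). Let $r\le2$. If the cell is a point $\chi$, then $\chi(b)\ne1$ for some $b\in B$, because $m(\chi)=0$. Otherwise $r=2$, and the cell is an arc of a circle $\chi(g)=\zeta$ with $g$ primitive. On this circle $m$ is a trigonometric polynomial in one variable, so it vanishes identically. Its constant term is $N^{-1}\sum_{b\in B\cap\bz g}\chi(b)$. Hence, for some $b\in B\cap\bz g$, the value $\chi(b)$ is a constant different from $1$ on the circle. This proves the claim.

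Let $q$ be a common multiple of the orders of those $\zeta_i$ which are roots of unity. If $R$ is prime to $q$, then $\zeta_i^{R^j}\ne1$ for all $j$. Since $1$ is a repelling fixed point of $z\mapsto z^R$, the sequence $\zeta_i^{R^j}$ does not converge to $1$.

By Lemma \ref{cells}, there is a unit vector $f\in\one^\perp$ orthogonal to $\be_\chi$ for all $\chi$ in curved cells. Assume that a Fourier frame exists. Apply Lemma \ref{limit} with $H=\{\bchi:\chi_j=\chi_{j+1}^R\text{ for }j<l\}$ and $F=\one\otimes\dots\otimes\one\otimes f$. If $\chi_l$ lies in the $i$-th flat, then $\be_{\chi_{l-j}}$ lies in the hyperplane $v(b_i)=\zeta_i^{R^j}v(b_i')$. By \eqref{lower} and \eqref{proj},
$$
C_1\le C_2\sum_i\prod_{j=1}^{l-1}\Big(1-\frac{|1-\zeta_i^{R^j}|^2}{2N}\Big).
$$
The right side tends to $0$ as $l\to\infty$, a contradiction. The last assertion now follows from Theorem \ref{exist}.
\end{proof}

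For $N=2$ the proof gives $q=2$, which is the theorem of \cite{DLT26}. Combining our results with Proposition \ref{examples}, we obtain the following.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $B\subset\bz^2$ be non-collinear, with $p_B$ irreducible. For all large primes $p$, the measure $\mu(p,B)$ is frame-spectral if and only if $B$ is centrally symmetric.
\item Let $N\ge5$. For almost every $N$-point set $B\subset\br^d$, all self-affine measures $\mu(R,B)$ with $\|R^{-1}\|$ small enough are frame-spectral. This holds for no set with $2\le N\le4$.
\item Let $B$ consist of $0$ and the standard basis of $\br^d$. For all large primes $p$, the measure $\mu(p,B)$ is frame-spectral if and only if $d\ge4$.
\end{enumerate}
\end{corollary}

\begin{example}\label{carpet}
Let $B=\{-1,0,1\}^2\setminus\{(0,0)\}$ be the digit set of the Sierpi\'nski carpet. For every matrix $R$ with $\|R^{-1}\|$ small enough, $\mu(R,B)$ is frame-spectral but not spectral.
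\end{example}

\begin{proof}
Put $u=z^{-1}+1+z$. Then $wp_B(z,w)=uw^2+(u-1)w+u$. The coefficients are coprime. The discriminant $-(u+1)(3u-1)$ has simple zeros at the roots of $3z^2+2z+3$, so it is not a square. Thus $p_B$ is irreducible, $B$ is curved, and Theorem \ref{exist} gives a frame.

The central hole excludes orthonormal bases, as holes do for spectral sets \cite{LM22}. Suppose that $E(\Lambda)$ is an orthonormal basis; we may assume that $0\in\Lambda$. Put
$$
m_j(\lambda)=\frac18\sum_{b\in B}e^{2\pi i\ip{\lambda}{R^{-j}b}},\qquad c_\lambda=\prod_{j\ge2}|m_j(\lambda)|^2.
$$
Parseval's identity for the indicators of the first-level pieces gives $\sum c_\lambda<\infty$ and $\sum_\lambda c_\lambda e^{2\pi i\ip{\lambda}{R^{-1}\delta}}=0$ for $\delta\in\Delta\setminus\{0\}$. Since $B\subset\Delta\setminus\{0\}$, it follows that $\sum_\lambda c_\lambda m_1(\lambda)=0$. But $c_\lambda|m_1(\lambda)|^2=|\widehat\mu(\lambda)|^2=0$ for $\lambda\in\Lambda\setminus\{0\}$, so this sum equals $1$.
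\end{proof}

\section{Non-existence for Pisot units}

A \emph{Pisot unit} is a real algebraic unit $\theta>1$ whose other conjugates have modulus less than $1$. Let $\eta$ be the largest of these moduli. The next theorem makes no assumption on the zeros of the mask.

\begin{theorem}\label{pisot}
Let $\theta$ be a Pisot unit and let $B\subset\bz^d$. Assume that $\mu(\theta,B)$ has no overlap. Then it is not frame-spectral in either of the following cases:
\begin{enumerate}
\item $\displaystyle\frac{\log N}{\log\theta}>d-\frac{\log(1/\eta)}{\log(\theta/\eta)}$;
\item $d=1$ and $\theta$ is quadratic.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that a Fourier frame exists. Let $\ell$ be large, let $\ell'$ be the least integer with $\eta^{-\ell'}\ge\theta^\ell$, and put $L=\ell+\ell'+1$. The constants below do not depend on $\ell$. Apply Lemma \ref{limit} with the group $\bz^d$, with $l=3L$, and with $H$ the closure of $\{(\chi_j(\xi))_{j\le3L}:\xi\in\br^d\}$. Let $W=\{L+1,\dots,2L\}$, and let $\E_W$ be the projection onto the functions of the positions in $W$. Summing \eqref{lower} over an orthonormal basis of its range gives
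\begin{equation}\label{trace}
C_1N^L\le C_2+\sum_{k\in W}\int_{\chi_k\in Z}\|\E_W\be_{\bchi}\|^2\,d\nu.
\end{equation}

Fix $k\in W$ and let $J=\{k-\ell,\dots,k+\ell'\}$. For $y\in B^J$ put $t(y)=\sum_{j\in J}\theta^{k-j}y_j$. The map $t$ is injective, by the no-overlap condition. Write $y\sim y'$ if $t(y)-t(y')\in\bz^d$, and let $\mathcal N$ be the number of classes. Let $\Pi$ be the projection which averages over the classes and acts as the identity on the positions outside $J$.

\smallskip

\emph{Step 1: $\tr(\E_W\Pi)\le C\mathcal N$.} The set $W$ contains $\{k-\ell,\dots,k\}$ or $\{k,\dots,k+\ell'\}$. Suppose that $y\sim y'$ and that $y=y'$ on $W\cap J$. Then the integer vector $t(y)-t(y')$ involves only negative powers of $\theta$, or only positive ones. In the first case it is bounded. In the second case it is also bounded, as we see by replacing $\theta$ with a conjugate. So each $y$ admits at most $C$ such $y'$. Since $\#J=\#W$, computing the trace in the basis of point masses gives
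$$
\tr(\E_W\Pi)=\sum_{y\in B^J}\frac{\#\{y'\sim y:\ y'=y\text{ on }W\cap J\}}{\#\{y':y'\sim y\}}\le C\mathcal N.
$$

\smallskip

\emph{Step 2: the integrals in \eqref{trace}.} Let $\bchi\in H$ and write $\chi_k(g)=e^{2\pi i\ip{v}{g}}$. Put $u_v(y)=e^{2\pi i\ip{v}{t(y)}}$. By the definition of $H$, the function $\overline{u_v}\,\be_{\bchi}$ is constant on classes. Hence $\be_{\bchi}=u_v\Pi\,\overline{u_v}\,\be_{\bchi}$.

Let $v$ range over a cube $S$ of side $\theta^{-\ell}$. Since $|t(y)|\le C\theta^\ell$, Taylor expansion about the centre of $S$ gives $u_v=\sum_nc_n(v)\varphi_n$. Here the $\varphi_n$ do not depend on $v$, $|\varphi_n|\le1$, and $\sum_n\sup_S|c_n|\le C$. The matrices of $\E_W$ and $\Pi$ have non-negative entries, so the Hilbert--Schmidt norms satisfy
$$
\|\E_W\varphi_n\Pi\,\overline{\varphi_{n'}}\|_{HS}^2\le\tr(\E_W\varphi_n\Pi\,\overline{\varphi_n})\le\tr(\E_W\Pi).
$$
By \eqref{bessel}, $\int\|X\be_{\bchi}\|^2d\nu\le C_2\|X\|_{HS}^2$ for every operator $X$. Minkowski's inequality and Step 1 now give $\int_{\chi_k\in S}\|\E_W\be_{\bchi}\|^2d\nu\le C\mathcal N$.

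The real algebraic set $Z$ has dimension at most $d-1$, so it is covered by $C\theta^{(d-1)\ell}$ such cubes \cite[Chapter 5]{YC04}. Therefore \eqref{trace} implies
\begin{equation}\label{count}
N^L\le CL\,\theta^{(d-1)\ell}\mathcal N.
\end{equation}

\smallskip

\emph{Step 3: counting the classes.} Reduce a coordinate of $t(y)$ modulo $1$ by subtracting an integer of size at most $C\theta^\ell$. We get an element of $\bz[\theta]\cap[0,1)$. For any other conjugate $\theta'$ of $\theta$, the corresponding conjugate of this element has modulus at most $C|\theta'|^{-\ell'}+C\theta^\ell\le C|\theta'|^{-\ell'}$. The conjugates embed $\bz[\theta]$ as a lattice, and $\prod|\theta'|=1/\theta$. So there are at most $C\theta^{\ell'}$ such elements, and $\mathcal N\le C\theta^{d\ell'}$.

Now \eqref{count} gives $N^L\le CL\theta^{dL-\ell}$. Since $\ell/L\to\log(1/\eta)/\log(\theta/\eta)$, this contradicts (1).

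In case (2) we have $\ell'=\ell$, and $\theta^i+\theta^{-i}\in\bz$ for even $i$. For such $i$, the class of $y$ depends on $(y_{k-i},y_{k+i})$ only through the difference of these digits. Hence $\mathcal N\le N^L(\#\Delta/N^2)^{\lfloor\ell/2\rfloor}$. As $\#\Delta<N^2$, this contradicts \eqref{count}.
\end{proof}

\begin{example}
Let $B$ be the carpet digit set and let $\theta=2+\sqrt3$. The first-level pieces are disjoint because $\theta>3$. Since $8>\theta^{3/2}$, the measure $\mu(\theta,B)$ has no Fourier frame, although $B$ is curved.

For $B=\{0,1\}$ there is no Fourier frame when $\theta>2$ is a quadratic unit. The same is true when $\theta\in(2,2\sqrt2)$ is a cubic Pisot unit with non-real conjugates, for example the real root of $x^3-2x^2-1$.
\end{example}

\begin{remark}
Three questions are not settled here. We have not determined how large $\epsilon$ can be in Theorem \ref{exist}. When $r\ge3$ and $N\ge5$, the counterexamples in Theorem \ref{main} use non-constant real matrices, and we do not know whether self-affine ones always exist. Finally, our construction gives no control of redundancy, so it does not decide whether the measures of Theorem \ref{exist} have exact Fourier frames, that is, Riesz bases of exponentials.
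\end{remark}

\begin{thebibliography}{DHW14}

\bibitem[Ax71]{Ax71} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem[DEL21]{DEL21} D. E. Dutkay, S. Emami and C.-K. Lai, \emph{Existence and exactness of exponential Riesz sequences and frames for fractal measures}, J. Anal. Math. 143 (2021), 289--311.

\bibitem[DHL19]{DHL19} D. E. Dutkay, J. Haussermann and C.-K. Lai, \emph{Hadamard triples generate self-affine spectral measures}, Trans. Amer. Math. Soc. 371 (2019), 1439--1481.

\bibitem[DHW14]{DHW14} D. E. Dutkay, D. Han and E. Weber, \emph{Continuous and discrete Fourier frames for fractal measures}, Trans. Amer. Math. Soc. 366 (2014), 1213--1235.

\bibitem[DL14]{DL14} D. E. Dutkay and C.-K. Lai, \emph{Uniformity of measures with Fourier frames}, Adv. Math. 252 (2014), 684--707.

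\bibitem[DLT26]{DLT26} J. de Dios Pont, L. Liehr and M. A. Taylor, \emph{Cantor measures with odd base do not admit Fourier frames}, arXiv:2607.08656.

\bibitem[FS19]{FS19} D. Freeman and D. Speegle, \emph{The discretization problem for continuous frames}, Adv. Math. 345 (2019), 784--813.

\bibitem[FSW26]{FSW26} X.-Y. Fu, Z.-J. Song and W.-J. Wang, \emph{A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions}, arXiv:2607.10547.

\bibitem[Fug74]{Fug74} B. Fuglede, \emph{Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. 16 (1974), 101--121.

\bibitem[FW26]{FW26} X.-Y. Fu and W.-J. Wang, \emph{Nonexistence of frame measures for separated uniform consecutive-digit Bernoulli convolutions}, arXiv:2608.19676.

\bibitem[JP98]{JP98} P. E. T. Jorgensen and S. Pedersen, \emph{Dense analytic subspaces in fractal $L^2$-spaces}, J. Anal. Math. 75 (1998), 185--228.

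\bibitem[{\L}W02]{LaW02} I. {\L}aba and Y. Wang, \emph{On spectral Cantor measures}, J. Funct. Anal. 193 (2002), 409--420.

\bibitem[LM22]{LM22} N. Lev and M. Matolcsi, \emph{The Fuglede conjecture for convex domains is true in all dimensions}, Acta Math. 228 (2022), 385--420.

\bibitem[LW17]{LW17} C.-K. Lai and Y. Wang, \emph{Non-spectral fractal measures with Fourier frames}, J. Fractal Geom. 4 (2017), 305--327.

\bibitem[MSS15]{MSS15} A. W. Marcus, D. A. Spielman and N. Srivastava, \emph{Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015), 327--350.

\bibitem[Ste93]{Ste93} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem[Str90]{Str90} R. S. Strichartz, \emph{Fourier asymptotics of fractal measures}, J. Funct. Anal. 89 (1990), 154--187.

\bibitem[Str00]{Str00} R. S. Strichartz, \emph{Mock Fourier series and transforms associated with certain Cantor measures}, J. Anal. Math. 81 (2000), 209--238.

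\bibitem[W26]{W26} W.-J. Wang, \emph{Frame measure rigidity and fiber entropy for homogeneous self-similar measures}, arXiv:2611.14002.

\bibitem[WT26]{WT26} Z. Wang and W. Tang, \emph{Entropy and frame measures for self-affine measures}, arXiv:2611.20880.

\bibitem[YC04]{YC04} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}

\end{document}
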